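\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sa}{\mathrm{sa}}
\DeclareMathOperator{\spec}{sp}

\title{Selfless $C^*$-algebras are singly generated}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every separable selfless $C^*$-algebra is singly generated. More precisely, any non-scalar selfadjoint element generates the algebra together with a generic second selfadjoint element. This solves the generator problem for the reduced $C^*$-algebras of free groups, and of countable $C^*$-simple groups that are acylindrically hyperbolic or linear. It also gives single generation for tensor products and crossed products of selfless algebras, and the corresponding statement on pairs of generators for $\mathrm{II}_1$ factors.
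\end{abstract}
\maketitle

\section{Introduction}

A $C^*$-probability space $(A,\rho)$ is selfless, in the sense of Robert \cite{Robert}, if the diagonal embedding of $A$ in some ultrapower $A^{\cU}$ extends to a state preserving embedding of a nontrivial reduced free product $(A,\rho)*(C,\kappa)$. Such an algebra is simple. It is purely infinite if $\rho$ is not a trace, and otherwise it has a unique trace, stable rank one and strict comparison \cite{Robert,Gould}.

The first results for groups such as $\F_2$ are due to Amrutam, Gao, Kunnawalkam Elayavalli and Patchell \cite{AGKP}. It is now known that $C_r^*(G)$ is selfless if $G$ has Ozawa's PHP property \cite{Ozawa}, or is a nontrivial linear group with trivial amenable radical \cite{Vigdorovich}. Gao, Junge, Kunnawalkam Elayavalli, Patchell and Robert \cite{GJKPR} recast selflessness in terms of semicircular systems over $C^*$-correspondences. They obtained many further examples, and showed that selflessness turns into absorption of the Jiang--Su algebra $\cZ$ under nuclearity assumptions. Its relation to comparison and pureness is developed in \cite{RobertSC,GouldRobert}.

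These works present selflessness as a substitute for $\cZ$-stability that needs no central sequences, and one would like to know how much of the theory of $\cZ$-stable algebras it retains. The generator problem is a natural test. Thiel and Winter proved that separable unital $\cZ$-stable algebras are singly generated \cite{ThielWinter}, following the results of Olsen and Zame for stable and UHF-stable algebras \cite{OlsenZame}. Thiel showed that generators are generic if, in addition, the real rank is zero \cite{Thiel}. All of these arguments use a tensor factor, and they do not apply to $C_r^*(\F_n)$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $(A,\rho)$ be a selfless $C^*$-probability space, with $A$ separable. For every non-scalar $a\in A_{\sa}$, the set
\[
\{b\in A_{\sa}: C^*(a,b)=A\}
\]
is a dense $G_\delta$ subset of $A_{\sa}$. In particular, $A$ is singly generated, and its generators form a dense $G_\delta$ subset of $A$.
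\end{theorem}

The element $a$ may, for instance, be a nonzero projection of arbitrarily small trace. The statement is analogous to the $\frac32$-generation of finite simple groups, in which every nontrivial element belongs to a generating pair \cite{GuralnickKantor}. Combining it with \cite{Ozawa,Vigdorovich} gives:

\begin{corollary}
Let $G\neq\{1\}$ be a countable group which is acylindrically hyperbolic with trivial finite radical, or linear with trivial amenable radical. Then $C_r^*(G)$ is singly generated. This includes $G=\F_n$ for $2\leq n\leq\infty$ and $G=\mathrm{PSL}_n(\Z)$ for $n\geq2$.
\end{corollary}

The freedom in the choice of $a$ also gives results for non-simple algebras.

\begin{theorem}\label{thm:products}
Let $A$ be separable and selfless. Then $A\otimes_{\max}B$ is singly generated for every separable unital $C^*$-algebra $B$. So are the full and reduced crossed products of $A$ by any action of a countable group.
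\end{theorem}

Since $\cZ$ is selfless \cite{Robert}, the case $A=\cZ$ recovers the theorem of Thiel and Winter. The proof of Theorem \ref{thm:main} takes place in a reduced free product, so it can be transferred to tracial ultrapowers as well.

\begin{theorem}\label{thm:factors}
Let $M$ be a $\mathrm{II}_1$ factor with separable predual, and let $a\in M_{\sa}$ be non-scalar. The elements $b\in M_{\sa}$ with $W^*(a,b)=M$ form a dense $G_\delta$ set in the norm topology.
\end{theorem}

The closest earlier work that we know is OpenAI's isomorphism of the free group factors \cite{OpenAI}, which shows in particular that they are all singly generated. On the $C^*$-side there are the isomorphism theorems for reduced free products in \cite{HirshbergPhillips,ELN}. We claim no priority for the single generation of $\mathrm{II}_1$ factors contained in Theorem \ref{thm:factors}. Our contribution is generation in norm, with one generator prescribed, for algebras that need not have any free or tensor decomposition.

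The proof has two parts. In the first, a finite set is stored approximately in one element of a small corner, from which it can be recovered with the help of free Haar unitaries. It rests on the idea that a very small change in one letter can steer a long word. As we understand it, this idea underlies \cite{OpenAI}, and we credit it to that work, although we use none of its results. Here we only give each word a slight bias towards the element to be stored, and then average over many words. In the second part, we show that a small perturbation of $b$ has room both for the stored element and for the free unitaries. This uses the Toeplitz--Pimsner method of \cite{Ozawa,GJKPR}.

Some regularity assumption is necessary in Theorem \ref{thm:main}; see Remark \ref{rem:villadsen}. We do not prove that single generation follows from the existence of a weakly selfless unital completely positive map in the sense of \cite{GJKPR}. Nor do we settle whether all $C^*$-simple groups are selfless.

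\subsection*{Organization of the paper}
Section \ref{sec:prelim} collects the facts that we use. Section \ref{sec:words} contains the argument with long words. In Section \ref{sec:free} we construct approximate generators in a reduced free product, and in Section \ref{sec:applications} we deduce the theorems above.

\section{Preliminaries}\label{sec:prelim}

Apart from ideals and hereditary subalgebras, all $C^*$-algebras and $*$-homomorphisms are unital, and $C^*(X)$ is the unital $C^*$-algebra generated by $X$. If $C^*(X)$ has no characters, then $X$ also generates it without the unit. So this convention does not affect the theorems above.

\subsection{Approximate containment}
For a finite set $F$, write $F\subset_\epsilon D$ if every element of $F$ is at distance less than $\epsilon$ from $D$. A relation $F\subset_\epsilon C^*(X)$ is witnessed by finitely many $*$-polynomials in finitely many elements of $X$. It therefore survives small perturbations of these elements and is preserved by $*$-homomorphisms. If it holds in an ultrapower, then it holds at almost every coordinate.

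\subsection{Semicircular systems}\label{subsec:semicircular}
Call a state $\rho$ on $C$ \emph{separating} if its GNS representation $\pi_\rho$ is faithful and its normal extension to $\pi_\rho(C)''$ is faithful. Faithful traces are separating, and so are reduced free products of separating states \cite[Section 1.6]{VDN}.

A selfadjoint element is \emph{diffuse} if it has no eigenvalues in the GNS representation. For a separating state, this is equivalent to its distribution having no atoms. The spectrum of a diffuse element $b$ has no isolated points. Its distribution function $\Phi$ is continuous, and $\exp(2\pi i\Phi(b))$ is a Haar unitary in $C^*(b)$.

For $1\leq n\leq\infty$, let $\cS_n$ be the tracial $C^*$-algebra generated by $n$ free standard semicircular elements $s_1,s_2,\ldots$. All free products are reduced.

Let $\cT(C)$ be the Toeplitz--Pimsner algebra of the correspondence $C\otimes_\rho C$. It is generated by $C$ and an isometry $\ell$ with
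\[
\ell^*y\ell=\rho(y)1,\qquad y\in C.
\]
The subalgebra $C^*(C,\ell+\ell^*)$ is $C*\cS_1$, and the vacuum expectation restricts to the canonical expectation onto $C$ \cite[Lemma 7.2]{GJKPR}. The kernel of the vacuum expectation is densely spanned by monomials that begin with $y\ell$ or end with $\ell^*y$, where $y\in C$. For a countable sum of copies of $C\otimes_\rho C$, the universal property of the Toeplitz--Pimsner algebra gives the following lemma; see \cite[Lemmas 2.1, 3.7 and 7.2]{GJKPR}.

\begin{lemma}\label{lem:universal}
Let $C\subseteq Q$ be $C^*$-algebras. Suppose that $\Lambda_1,\Lambda_2,\ldots\in Q$ satisfy $\Lambda_p^*y\Lambda_q=\delta_{pq}\rho(y)1$ for all $y\in C$. Then the inclusion of $C$ extends to a $*$-homomorphism $C*\cS_\infty\to Q$ with $s_p\mapsto\Lambda_p+\Lambda_p^*$.
\end{lemma}

\subsection{Selflessness}
We need three facts.
\begin{enumerate}[(S1)]
\item If $(A,\rho)$ is selfless, then the diagonal embedding in some ultrapower extends to a $*$-homomorphism $A*\cS_\infty\to A^{\cU}$. Moreover, each $A*\cS_n$ is selfless \cite[Theorems 7.3 and 7.8]{GJKPR}.
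\item A selfless algebra is simple and infinite dimensional. It is purely infinite if its state is not a trace \cite{Robert,Gould}.
\item A simple purely infinite algebra is selfless with respect to every state \cite[Theorem 3]{Ozawa}.
\end{enumerate}

\subsection{Freeness in tracial algebras}
Let $P$ have a faithful trace $\tau$, and regard it inside $\pi_\tau(P)''$. For a subalgebra $B$, let $E_B$ be the trace preserving expectation onto $B''$. A \emph{Haar family over $B$} is a family of Haar unitaries that are free from each other and jointly free from $B$. The following facts are standard.
\begin{enumerate}[(F1)]
\item If $B,N_1,\ldots,N_n$ are free, then the algebras $C^*(B,N_j)$ are free with amalgamation over $B$. In particular, $E_B(x_1\cdots x_n)=E_B(x_1)\cdots E_B(x_n)$ for $x_j\in C^*(B,N_j)$.
\item If $g$ is a Haar unitary free from $B$, then so is $ugv$ for all unitaries $u,v\in B$.
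\item If $\Gamma$ is the free group generated by a Haar family over $B$, then the algebras $\gamma B\gamma^*$, $\gamma\in\Gamma$, are free.
\end{enumerate}
We also use a simple form of Voiculescu's inequality.

\begin{lemma}\label{lem:voiculescu}
Let $M_1,\ldots,M_n$ be free with amalgamation over $B$, and let $x_j\in M_j$ satisfy $E_B(x_j)=0$. Then $\|\sum_jx_j\|\leq2\sqrt n\max_j\|x_j\|$.
\end{lemma}

\begin{proof}
Work on the $L^2$-space of the algebra generated by the $M_j$. Let $Q_j$ be the projection onto the closed span of the reduced words whose first letter lies in $M_j$. These projections are mutually orthogonal, and $(1-Q_j)x_j(1-Q_j)=0$. Hence
\[
\sum_jx_j=\sum_jQ_jx_j+\sum_j(1-Q_j)x_jQ_j.
\]
Each sum on the right has norm at most $\sqrt n\max_j\|x_j\|$.
\end{proof}

\section{Long words}\label{sec:words}

In this section $C$ is a $C^*$-algebra with a faithful trace $\tau$.

\begin{theorem}\label{thm:storage}
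Let $c\in C$ be a nonzero positive contraction, let $F\subseteq C$ be finite, and let $\epsilon>0$. There is a selfadjoint $y\in C*\cS_\infty$ such that
\[
F\subset_\epsilon C^*(\cS_\infty,cyc).
\]
\end{theorem}

We first treat a single word. In the next lemma, $w$ stands for the word and $w_1,\ldots,w_L$ for its initial segments. As $L$ grows the perturbation $k$ tends to zero, but the bias that it produces does not.

\begin{lemma}\label{lem:bias}
Let $h,c\in C$ be contractions with $c\geq0$, and let $0<\delta\leq\frac14$. Let $w_1,\ldots,w_L,w\in C*\cS_\infty$ be a Haar family over $C$. Set
\[
x=-i\delta(hw^*-wh^*),\qquad k=\frac1L\sum_{l=1}^Lcw_l^*xw_lc,
\]
and
\[
Y=(w_1e^{ik}w_1^*)(w_2e^{ik}w_2^*)\cdots(w_Le^{ik}w_L^*)\,w.
\]
Then $k$ is selfadjoint, $\|k\|\leq4\delta/\sqrt L$, and
\[
\|E_C(Y)-\delta\tau(c)^2h\|\leq24\delta^2.
\]
\end{lemma}

\begin{proof}
Put $B=C^*(C,w)$. The element $x\in B$ is selfadjoint, with $\tau(x)=0$ and $\|x\|\leq2\delta$. Let $\Gamma$ be the group generated by $w_1,\ldots,w_L$. By (F3), the algebras $B_\gamma=\gamma B\gamma^*$, $\gamma\in\Gamma$, are free. Applying Lemma \ref{lem:voiculescu} to the elements $w_l^*xw_l$ gives the bound on $\|k\|$.

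Write $k_j=w_jkw_j^*$, $c_j=w_jcw_j^*$ and $\gamma_{jl}=w_jw_l^*$. Then
\begin{equation}\label{eq:kj}
k_j=\frac1Lc_jxc_j+\frac1L\sum_{l\neq j}c_j(\gamma_{jl}x\gamma_{jl}^*)c_j.
\end{equation}
Let $N_j$ be generated by $B_{w_j}$ and the algebras $B_{\gamma_{jl}}$ with $l\neq j$. The elements $1$, $w_j$ and $\gamma_{jl}$, where $j$ and $l\neq j$ vary, are pairwise distinct in $\Gamma$. So $B,N_1,\ldots,N_L$ are free. Since $k_j\in C^*(B,N_j)$, (F1) shows that $U=e^{ik_1}\cdots e^{ik_L}$ satisfies
\begin{equation}\label{eq:product}
E_B(U)=E_B(e^{ik_1})\cdots E_B(e^{ik_L}).
\end{equation}

Since $c_j$ is free from $B$ and $\tau(x)=0$, we have $E_B(c_jxc_j)=\tau(c)^2x$. For $l\neq j$, the element $c_j(\gamma_{jl}x\gamma_{jl}^*)c_j$ lies in $N_j$ and has trace $\tau(c^2)\tau(x)=0$, so $E_B$ annihilates it. By \eqref{eq:kj}, $E_B(k_j)=\tau(c)^2x/L$. Therefore $E_B(e^{ik_j})=1+m_j$, where
\[
\Big\|m_j-\frac iL\tau(c)^2x\Big\|\leq\frac{\|k\|^2}2\leq\frac{8\delta^2}L.
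\]
The number $S=\sum_j\|m_j\|$ satisfies $S\leq2\delta+8\delta^2\leq4\delta\leq1$. Expanding the product in \eqref{eq:product} gives
\[
\Big\|E_B(U)-1-\sum_jm_j\Big\|\leq e^S-1-S\leq S^2\leq16\delta^2.
\]
It follows that $\|E_B(U)-1-i\tau(c)^2x\|\leq24\delta^2$.

Finally, $Y=Uw$ and $w\in B$, so $E_C(Y)=E_C(E_B(U)w)$. Freeness gives $E_C(w)=E_C(wh^*w)=0$. Hence
\[
E_C\big((1+i\tau(c)^2x)w\big)=\delta\tau(c)^2E_C(h-wh^*w)=\delta\tau(c)^2h.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:storage}]
We may assume that $F$ is a nonempty set of contractions. Since $\tau(c)>0$, we can choose $0<\delta\leq\frac14$ with $26\delta<\epsilon\tau(c)^2$. Choose $J\in\N$ with $4/\sqrt J\leq\delta^2$. Let $h_1,\ldots,h_M$ be a list in which each element of $F$ occurs exactly $J$ times. Choose integers $L_1>M^2$ and $L_{m+1}\geq(ML_m/\delta^2)^2$, so that
\begin{equation}\label{eq:scales}
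\sum_{n=1}^ML_n^{-1/2}<1,\qquad L_m\sum_{n=m+1}^ML_n^{-1/2}\leq\delta^2\quad(1\leq m\leq M).
\end{equation}
Inside $\cS_\infty$, choose a Haar family $(g_{m,j})$ over $C$, indexed by $1\leq m\leq M$ and $1\leq j\leq L_m+1$. For a unitary $u$, set
\[
\Omega_m(u)=g_{m,1}\,u\,g_{m,2}\,u\cdots g_{m,L_m}\,u\,g_{m,L_m+1}.
\]
Then $\|\Omega_m(u)-\Omega_m(u')\|\leq L_m\|u-u'\|$.

Let $C_m=C^*(C,g_{n,j}:n\leq m)$. We construct unitaries $u_m\in C_m$, starting with $u_0=1$. Given $u_{m-1}$, put
\[
w_{m,j}=g_{m,1}u_{m-1}\cdots g_{m,j}u_{m-1}\quad(1\leq j\leq L_m),\qquad w_m=\Omega_m(u_{m-1}).
\]
By (F2), $w_{m,j}$ is a Haar unitary free from $C^*(C_{m-1},g_{m,1},\ldots,g_{m,j-1})$. This algebra contains $C$ and all the previously defined $w$'s. The same holds for $w_m$, with $j=L_m+1$. Thus all the unitaries $w_{n,j}$ and $w_n$ with $n\leq m$ form a single Haar family over $C$.

Let $k_m$ and $Y_m$ be the elements given by Lemma \ref{lem:bias} for $h_m$ and the family $w_{m,1},\ldots,w_{m,L_m},w_m$. Define
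\[
u_m=u_{m-1}e^{ik_m}.
\]
We have $\|k_m\|\leq L_m^{-1/2}$. Since $w_{m,j-1}^*w_{m,j}=g_{m,j}u_{m-1}$ and $w_{m,L_m}^*w_m=g_{m,L_m+1}$, the product defining $Y_m$ simplifies to
\[
Y_m=\Omega_m(u_m).
\]
By \eqref{eq:scales}, the later perturbations hardly change this word:
\begin{equation}\label{eq:later}
\|\Omega_m(u_M)-Y_m\|\leq\delta^2.
\end{equation}

The unitary $Y_m$ belongs to $C^*(C,w_{m,1},\ldots,w_{m,L_m},w_m)$. By (F1), these algebras are free with amalgamation over $C$ as $m$ varies. For $h\in F$, Lemma \ref{lem:voiculescu} therefore gives
\[
\Big\|\frac1J\sum_{m:\,h_m=h}\big(Y_m-E_C(Y_m)\big)\Big\|\leq\frac4{\sqrt J}\leq\delta^2.
\]
Together with Lemma \ref{lem:bias} and \eqref{eq:later}, this yields
\[
\Big\|\frac1J\sum_{m:\,h_m=h}\Omega_m(u_M)-\delta\tau(c)^2h\Big\|\leq26\delta^2.
\]
Dividing by $\delta\tau(c)^2$, we obtain $F\subset_\epsilon C^*(\cS_\infty,u_M)$.

Each $k_m$ lies in the hereditary subalgebra $H=\overline{c(C*\cS_\infty)c}$, so $u_M-1\in H$. Also $\|u_M-1\|<1$, by \eqref{eq:scales}. Thus $u_M=e^{it}$ for a selfadjoint $t\in H$. It remains to approximate $t$ closely enough by an element $cyc$ with $y$ selfadjoint.
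\end{proof}

\section{Generators in a reduced free product}\label{sec:free}

Throughout this section, $A$ is a separable $C^*$-algebra with a separating state $\rho$. Fix a non-scalar $a\in A_{\sa}$, an element $b_0\in A_{\sa}$, and $\epsilon>0$. Subtracting a scalar from $a$, we assume that $\rho(a)=0$. Set
\[
C=A*\cS_2,\qquad P=A*\cS_3=C*C^*(s_3).
\]
The free product states are also denoted by $\rho$.

\begin{theorem}\label{thm:density}
Suppose that $\rho$ is a trace, or that $P$ is simple and purely infinite. For every finite $F\subseteq A$ there is $b\in P_{\sa}$ with $\|b-b_0\|<\epsilon$ and $F\subset_\epsilon C^*(a,b)$.
\end{theorem}

The proof uses three lemmas. The first moves $b_0$ into general position with respect to $a$.

\begin{lemma}\label{lem:position}
There is a diffuse $b_1\in C_{\sa}$ with $\|b_1-b_0\|<\epsilon/3$ and the following property. For every nonzero $e\in C^*(b_1)_+$ there are $\kappa,r>0$ such that
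\begin{equation}\label{eq:position}
f(b_1)\,ae^2a\,f(b_1)\geq\kappa f(b_1)^2
\end{equation}
for every real $f\in C(\spec b_1)$ whose support has diameter at most $r$.
\end{lemma}

\begin{proof}
Let $C_0=A*C^*(s_1)$ and $b'=b_0+\eta s_1$, where $\eta>0$ is small. Free convolution with a semicircular law has a density \cite{Biane}, so $b'$ is diffuse. Let $v=\exp(i\eta s_2)$ and $b_1=v^*b'v$. Then $b_1$ is diffuse, and $\|b_1-b_0\|<\epsilon/3$ for small $\eta$. After conjugating by $v$, it suffices to prove \eqref{eq:position} with $b'$ in place of $b_1$ and $x=vav^*$ in place of $a$.

Let $e\in C^*(b')_+$ be nonzero. Set $Z=xe^2x$, and let $E\colon C\to C_0$ be the canonical expectation. Write $v=\alpha+v_0$ with $\alpha=\rho(v)$, and note that $|\alpha|<1$. Then
\[
ex=|\alpha|^2ea+\bar\alpha\,ev_0a+\alpha\,eav_0^*+ev_0av_0^*.
\]
Since $\rho(a)=0$, the last term is a reduced word with two letters from $C^*(s_2)$. It is orthogonal to the other three terms for the inner product $E(y^*y')$. Hence
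\[
E(Z)\geq E\big((ev_0av_0^*)^*(ev_0av_0^*)\big)=\rho(e^2)\rho(a^2)(1-|\alpha|^2)^2.
\]
The right-hand side is a positive scalar, which we call $2\kappa$.

Now view $C$ inside $\cT(C_0)$, with $s_2=\ell+\ell^*$. Let $q=f_1(b')$, where $0\leq f_1\leq1$ and the support of $f_1$ has diameter at most $3r$. For $y\in C_0$,
\[
\|qy\ell\|^2=\rho(y^*q^2y),\qquad\|\ell^*yq\|^2=\rho(yq^2y^*).
\]
The spectral measure of $b'$ for any normal positive functional has no atoms. So both quantities tend to zero as $r\to0$, uniformly in $f_1$. The element $Z-E(Z)$ is a norm limit of sums of monomials beginning with $y\ell$ or ending with $\ell^*y$. Consequently there is $r>0$ such that $\|q(Z-E(Z))q\|\leq\kappa$ for all such $q$.

If the support of $f$ has diameter at most $r$, we can choose $f_1$ as above with $f_1f=f$. Then
\[
f(b')Zf(b')=f(b')\big(E(Z)+q(Z-E(Z))q\big)f(b')\geq\kappa f(b')^2.\qedhere
\]
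\end{proof}

Next we flatten $b_1$ at the two ends of its spectrum. This makes room for two more elements.

\begin{lemma}\label{lem:room}
There are a $C^*$-subalgebra $D\subseteq C$, a positive contraction $c\in D$, and a unitary $z\in D$ commuting with $c$, with the following properties.
\begin{enumerate}[(i)]
\item The element $c$ is full in $D$, and $0$ is an accumulation point of $\spec c$.
\item For all $y\in C$, we have $\rho(ycz^n)\to0$ as $|n|\to\infty$.
\item Let $F\subseteq P$ be finite, and suppose that $F\subset_\epsilon C^*(D,cy_+c,cy_-c)$ for some $y_\pm\in P_{\sa}$. Then there is $b\in P_{\sa}$ with $\|b-b_0\|<\epsilon$ and $F\subset_\epsilon C^*(a,b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $b_1$ from Lemma \ref{lem:position}. Let $m_-$ and $m_+$ be the minimum and maximum of its spectrum. As the spectrum is infinite, there is a nonzero element $e_0=f_0(b_1)$ with $f_0\geq0$ compactly supported in $(m_-,m_+)$. Let $r_0$ be the constant given by Lemma \ref{lem:position} for $e_0$. Choose $0<t<\min(\epsilon/3,r_0/4)$ so small that $f_0$ is supported in the open interval
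\[
I=(\beta_-,\beta_+),\qquad\beta_-=m_-+t,\quad\beta_+=m_+-t.
\]
Define
\[
p_+=(b_1-\beta_+)_+,\qquad p_-=(\beta_--b_1)_+,\qquad b_2=b_1-p_++p_-,
\]
and let $D=C^*(a,b_2)$. The elements $p_\pm$ are nonzero and orthogonal. Moreover,
\[
\beta_-\leq b_2\leq\beta_+,\qquad b_2p_\pm=\beta_\pm p_\pm,\qquad\|b_2-b_1\|\leq t.
\]
The algebra $C^*(b_2)$ contains $f(b_1)$ whenever $f$ is constant on each of the two components of the complement of $I$.

Choose $t_0\in I\cap\spec b_1$. Let $c=f(b_1)$, where $0\leq f\leq1$ is supported in a short subinterval of $I$, vanishes at $t_0$, and is positive on a punctured neighbourhood of $t_0$. Then $c\in D$. Since $t_0$ is not isolated in $\spec b_1$, the point $0$ is an accumulation point of $\spec c$. If the subinterval is short enough, Lemma \ref{lem:position} applied to $p_+$ and $p_-$ gives $\kappa>0$ such that
\begin{equation}\label{eq:ends}
cap_\pm^2ac\geq\kappa c^2.
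\end{equation}

(i) Let $\mathcal J$ be the closed ideal of $D$ generated by $c$. Apply \eqref{eq:position} with $e=c$. Since ideals are hereditary, $\mathcal J$ contains $g(b_1)$ for every real function $g$ supported in a sufficiently short subinterval of $I$. A partition of unity then shows that $e_0\in\mathcal J$.

Now apply \eqref{eq:position} with $e=e_0$. It shows that $\mathcal J$ contains every selfadjoint $g(b_1)\in C^*(b_2)$ for which the support of $g$ in $\spec b_1$ has diameter at most $r_0$. Since $t<r_0/4$, the unit is a sum of such elements. Thus $\mathcal J=D$.

(ii) Let $\Phi$ be the distribution function of $b_1$. Put $z_1=\exp(2\pi i\Phi(b_1))$ and $z=\exp(2\pi i\Phi(b_2))\in D$. Since $f$ is supported in $I$, we have $cz^n=cz_1^n$ for all $n$. The powers of the Haar unitary $z_1$ are orthonormal in $L^2(C,\rho)$, so $\rho(ycz_1^n)\to0$.

(iii) Since $c^2\in D$, we may add scalars to $y_\pm$ and assume that they are positive. Let $T_\pm=p_\pm ac$ and $H_\pm=T_\pm^*T_\pm$. By \eqref{eq:ends}, the elements $H_\pm(H_\pm+1/n)^{-1}$ form an approximate unit for $\overline{cPc}$. Set
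\[
x_\pm=p_\pm T_\pm(H_\pm+1/n)^{-1}\,cy_\pm c\,(H_\pm+1/n)^{-1}T_\pm^*p_\pm\geq0.
\]
As $n\to\infty$,
\[
ca\,x_\pm\,ac=H_\pm(H_\pm+1/n)^{-1}\,cy_\pm c\,(H_\pm+1/n)^{-1}H_\pm\longrightarrow cy_\pm c.
\]
We have $a,c\in D$. So we can fix $n$ large enough that $F\subset_\epsilon C^*(D,x_+,x_-)$.

Let $b=b_2+\theta(x_+-x_-)$, where $\theta>0$ is so small that $\|b-b_0\|<\epsilon$. Then
\[
b-\beta_+=\theta x_+-(\beta_+-b_2+\theta x_-)
\]
is a difference of two orthogonal positive elements. Hence $\theta x_+=(b-\beta_+)_+$, and similarly $\theta x_-=(\beta_--b)_+$. It follows that $C^*(b)$ contains $x_+$, $x_-$ and $b_2$. Therefore $C^*(D,x_+,x_-)\subseteq C^*(a,b)$.
\end{proof}

The third lemma produces a whole semicircular system from one compressed semicircular element. Let $\cV$ be a free ultrafilter on $\N$.

\begin{lemma}\label{lem:system}
Suppose that $\rho=\tau$ is a trace. Let $D,c,z$ be as in Lemma \ref{lem:room}, and put $D_1=C^*(D,cs_3c)\subseteq P$. There is a $*$-homomorphism
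\[
\pi\colon C*\cS_\infty\to P^{\cV}
\]
which is the diagonal embedding on $C$ and maps $\cS_\infty$ into $D_1^{\cV}$.
\end{lemma}

\begin{proof}
View $P$ inside $\cT(C)$, with $s_3=\ell+\ell^*$. For $\alpha\in\N$, define
\[
\ell_\alpha=[(z^{\alpha n}\ell z^{-\alpha n})_n]\in\cT(C)^{\cV}.
\]
For $y\in C$, the element $\ell_\alpha^*(cyc)\ell_\beta$ is represented by the sequence
\[
\tau(cycz^{(\beta-\alpha)n})\,z^{(\alpha-\beta)n}.
\]
By Lemma \ref{lem:room}(ii),
\begin{equation}\label{eq:orthogonal}
\ell_\alpha^*(cyc)\ell_\beta=\delta_{\alpha\beta}\tau(cyc).
\end{equation}
Since $z\in D$ commutes with $c$, we also have
\begin{equation}\label{eq:inside}
c(\ell_\alpha+\ell_\alpha^*)c=[(z^{\alpha n}(cs_3c)z^{-\alpha n})_n]\in D_1^{\cV}.
\end{equation}

By fullness, there are $d_1,\ldots,d_m\in D$ with $\sum_id_ic^2d_i^*=1$. Choose an orthonormal basis $(\theta^\nu)_{\nu=1}^{m^2}$ of $M_m(\C)$, for the Hilbert--Schmidt inner product, consisting of selfadjoint matrices. Then
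\[
\sum_\nu\overline{\theta^\nu_{ij}}\,\theta^\nu_{i'j'}=\delta_{ii'}\delta_{jj'}.
\]
Relabel the $\ell_\alpha$ as $\ell_{p,\nu}$, with $p\in\N$ and $1\leq\nu\leq m^2$, and set
\[
\Lambda_p=\sum_{\nu,i,j}\theta^\nu_{ij}\,d_ic\,\ell_{p,\nu}\,cd_j^*.
\]
For $y\in C$, \eqref{eq:orthogonal} and the trace property give
\[
\Lambda_p^*y\Lambda_q=\delta_{pq}\sum_{i,j}\tau(cd_i^*yd_ic)\,d_jc^2d_j^*=\delta_{pq}\tau(y)1.
\]
Since each $\theta^\nu$ is selfadjoint, \eqref{eq:inside} shows that
\[
\Lambda_p+\Lambda_p^*=\sum_{\nu,i,j}\theta^\nu_{ij}\,d_ic(\ell_{p,\nu}+\ell_{p,\nu}^*)cd_j^*\in D_1^{\cV}.
\]
Lemma \ref{lem:universal} now provides $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:density}]
Take $D$ and $c$ from Lemma \ref{lem:room}. By part (iii) of that lemma, it suffices to find $y_\pm\in P_{\sa}$ with $F\subset_\epsilon C^*(D,cy_+c,cy_-c)$.

Suppose first that $\rho$ is a trace. Theorem \ref{thm:storage} gives a selfadjoint $y\in C*\cS_\infty$ with $F\subset_\epsilon C^*(\cS_\infty,cyc)$. Applying the homomorphism $\pi$ of Lemma \ref{lem:system}, we get
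\[
F\subset_\epsilon C^*(D_1^{\cV},c\pi(y)c)\quad\text{in }P^{\cV}.
\]
Write $\pi(y)=[(y_n)_n]$ with $y_n\in P_{\sa}$. For $\cV$-almost all $n$,
\[
F\subset_\epsilon C^*(D_1,cy_nc)=C^*(D,cs_3c,cy_nc).
\]
Take $y_+=s_3$ and $y_-=y_n$ for such an $n$.

Suppose now that $P$ is simple and purely infinite. The hereditary subalgebra $H=\overline{cPc}$ is separable, simple and purely infinite. It is not unital, because $0$ is an accumulation point of $\spec c$. So $H$ is stable \cite[Theorem 1.2]{Zhang}, and hence is generated by two selfadjoint elements \cite{OlsenZame}. Choose $d_i\in D$ with $\sum_id_ic^2d_i^*=1$. Every $h\in P$ can be written as
\[
h=\sum_{i,j}d_i\,(c^2d_i^*hd_jc^2)\,d_j^*,
\]
so $P=C^*(D,H)$. It remains to approximate the two generators of $H$ by elements of the form $cy_\pm c$.
\end{proof}

\section{Single generation}\label{sec:applications}

\subsection{Selfless $C^*$-algebras}

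\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\rho$ is a trace, then it is faithful because $A$ is simple, so it is separating.

Otherwise $A$ is simple and purely infinite, and (S3) allows us to change the state. Represent $A$ on a separable Hilbert space, and let $\rho$ be the restriction of a faithful normal state on $A''$. This state is separating and is not a trace. By (S1) and (S2), $A*\cS_3$ is simple and purely infinite. Thus Theorem \ref{thm:density} applies in both cases.

For a finite set $F\subseteq A$ and $\epsilon>0$, consider the open set
\[
O(F,\epsilon)=\{b\in A_{\sa}:F\subset_\epsilon C^*(a,b)\}.
\]
Let $b_0\in A_{\sa}$ and $0<\epsilon'\leq\epsilon$. Theorem \ref{thm:density} gives a selfadjoint $b\in A*\cS_3$ with $\|b-b_0\|<\epsilon'$ and $F\subset_{\epsilon'}C^*(a,b)$. By (S1), there is a $*$-homomorphism $\sigma\colon A*\cS_3\to A^{\cU}$ that is diagonal on $A$. Write $\sigma(b)=[(b_i)_i]$ with $b_i\in A_{\sa}$. For $\cU$-almost all $i$, we have $\|b_i-b_0\|<\epsilon'$ and $b_i\in O(F,\epsilon)$. Hence $O(F,\epsilon)$ is dense.

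Let $(h_n)_n$ be a dense sequence in $A$. Then
\[
\{b\in A_{\sa}:C^*(a,b)=A\}=\bigcap_nO(\{h_1,\ldots,h_n\},1/n),
\]
and this is a dense $G_\delta$ set by Baire's theorem.

The set of generators of $A$ is a $G_\delta$ set for the same reason. It is dense, because $C^*(a+ib)=C^*(a,b)$ and the non-scalar elements are dense in $A_{\sa}$.
\end{proof}

\subsection{Tensor products and crossed products}
Theorem \ref{thm:products} is a special case of the next result. For tensor products, take every $\alpha_j$ to be the identity and let the $x_j$ generate $B$. For crossed products, let the $x_j$ be the canonical unitaries.

\begin{theorem}
Let $A\subseteq N$ be a unital inclusion, with $A$ separable and selfless. Suppose that $N=C^*(A,x_1,x_2,\ldots)$, and that there are automorphisms $\alpha_j$ of $A$ with $x_jy=\alpha_j(y)x_j$ for all $y\in A$. Then $N$ is singly generated.
\end{theorem}

\begin{proof}
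Since $A$ is infinite dimensional, it contains pairwise orthogonal nonzero positive contractions $q_0,q_1,q_1',q_2,q_2',\ldots$. By Theorem \ref{thm:main}, there is $b\in A_{\sa}$ with $C^*(q_0,b)=A$.

By simplicity, we can choose $a_j\in A$ with $r_j=q_j^2a_j\alpha_j(q_j')^2\neq0$. After rescaling, we may assume that $\|a_jx_j\|\leq2^{-j}$. Put $y_j=q_ja_jx_jq_j'$ and
\[
y=\sum_{j\geq1}(y_j+y_j^*),\qquad t=\sum_{j\geq1}2^{-j}(q_j^2+q_j'^2)\in A.
\]
The element $y+t$ is positive and orthogonal to $q_0$. So $a=y+t-q_0$ has negative part $q_0$.

It follows that $C^*(a,b)$ contains $A$. It therefore contains $y$, and also $q_jyq_j'=r_jx_j$ for every $j$. Finally, $x_j$ lies in the closed span of $Ar_jx_jA=Ar_jAx_j$, because $A$ is simple. Hence $C^*(a,b)=N$.
\end{proof}

\subsection{$\mathrm{II}_1$ factors}

\begin{proof}[Proof of Theorem \ref{thm:factors}]
Let $F\subseteq M$ be finite and $\epsilon>0$. Let $O(F,\epsilon)$ be the set of $b\in M_{\sa}$ such that every element of $F$ is at $\|\cdot\|_2$-distance less than $\epsilon$ from $C^*(a,b)$. This set is open in norm. As before, it suffices to show that it is dense in norm.

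Fix $b_0\in M_{\sa}$ and $0<\epsilon'\leq\epsilon$, and let $A=C^*(a,b_0,F)$. By Popa's theorem \cite{Popa}, for each separable subalgebra of the tracial ultrapower $M^\omega$ there is a Haar unitary in $M^\omega$ free from it. Applying this three times gives a trace preserving embedding $A*\cS_3\subseteq M^\omega$ that is diagonal on $A$.

Theorem \ref{thm:density} now gives a selfadjoint $b\in M^\omega$ with $\|b-b_0\|<\epsilon'$ and $F\subset_{\epsilon'}C^*(a,b)$. Lift $b$ to a sequence of selfadjoint elements $b_n\in M$ with $\|b_n-b_0\|\leq\epsilon'$. Then $b_n\in O(F,\epsilon)$ for $\omega$-almost all $n$.
\end{proof}

We finish by showing that simplicity and uniqueness of the trace cannot replace selflessness in Theorem \ref{thm:main}.

\begin{remark}\label{rem:villadsen}
The following construction and Euler class argument go back to Villadsen \cite{Villadsen}, and we do not claim the observation as new.

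Let $X_0$ be a point and $E_0$ the trivial line bundle. Define
\[
X_{n+1}=X_n\times\C P^{2^{n+1}},\qquad E_{n+1}=E_n\oplus\big((E_n)_{x_n}\otimes\zeta_n\big),
\]
where $x_n\in X_n$, the bundle $\zeta_n$ is the tautological line bundle of the new factor, and pullbacks are understood. Let $A_n$ be the algebra of endomorphisms of $E_n$, with connecting maps $f\mapsto f\oplus(f(x_n)\otimes1)$. Choose the points $x_n$ so that every tail of the sequence projects densely to each earlier space. Then $A=\varinjlim A_n$ is simple and nuclear, with a unique trace.

We have $E_n=\C\oplus F_n$, where $F_n=\bigoplus_{j<n}\zeta_j^{\oplus2^j}$. The Euler class of $F_n\oplus F_n$ is $\prod_{j<n}c_1(\zeta_j)^{2^{j+1}}$, which is nonzero. Let $\xi$ be the unit section of the trivial summand. For $a_1,a_2\in(A_n)_{\sa}$, the components of $a_1\xi$ and $a_2\xi$ in $F_n$ must then vanish at a common point. The vector state $\omega$ at that point satisfies $\omega(a_i^2)=\omega(a_i)^2$ for $i=1,2$.

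By extension of states and compactness, such a state exists on $A$ for every pair $a_1,a_2\in A_{\sa}$. It restricts to a character of $C^*(a_1,a_2)$. Hence $A$ is not singly generated.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AGKP} T. Amrutam, D. Gao, S. Kunnawalkam Elayavalli and G. Patchell, \emph{Strict comparison in reduced group $C^*$-algebras}, Invent. Math. \textbf{242} (2025), 639--657.

\bibitem{Biane} P. Biane, \emph{On the free convolution with a semi-circular distribution}, Indiana Univ. Math. J. \textbf{46} (1997), 705--718.

\bibitem{ELN} G. A. Elliott, C. G. Li and Z. Niu, \emph{Classification of reduced free products of nuclear $C^*$-algebras}, arXiv:2610.36459.

\bibitem{GJKPR} D. Gao, M. Junge, S. Kunnawalkam Elayavalli, G. Patchell and L. Robert, \emph{Selfless $C^*$-correspondences, operator valued $C^*$-probability spaces and completely positive maps}, arXiv:2607.20361.

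\bibitem{Gould} M. Gould, \emph{The selfless dichotomy}, arXiv:2606.09654.

\bibitem{GouldRobert} M. Gould and L. Robert, \emph{Regularity and selfless cp maps}, arXiv:2610.34000.

\bibitem{GuralnickKantor} R. M. Guralnick and W. M. Kantor, \emph{Probabilistic generation of finite simple groups}, J. Algebra \textbf{234} (2000), 743--792.

\bibitem{HirshbergPhillips} I. Hirshberg and N. C. Phillips, \emph{An isomorphism theorem for infinite reduced free products}, arXiv:2602.10220.

\bibitem{OlsenZame} C. L. Olsen and W. R. Zame, \emph{Some $C^*$-algebras with a single generator}, Trans. Amer. Math. Soc. \textbf{215} (1976), 205--217.

\bibitem{OpenAI} OpenAI, \emph{An isomorphism of the free group factors}, preprint, September 2026, available at github.com/openai/math.

\bibitem{Ozawa} N. Ozawa, \emph{Proximality and selflessness for group $C^*$-algebras}, arXiv:2508.07938.

\bibitem{Popa} S. Popa, \emph{Free-independent sequences in type $\mathrm{II}_1$ factors and related problems}, Ast\'erisque \textbf{232} (1995), 187--202.

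\bibitem{Robert} L. Robert, \emph{Selfless $C^*$-algebras}, Adv. Math. \textbf{478} (2025), 110409.

\bibitem{RobertSC} L. Robert, \emph{Strict comparison and selflessness}, arXiv:2609.15776.

\bibitem{Thiel} H. Thiel, \emph{Generators in $\cZ$-stable $C^*$-algebras of real rank zero}, J. Noncommut. Geom. \textbf{16} (2022).

\bibitem{ThielWinter} H. Thiel and W. Winter, \emph{The generator problem for $\cZ$-stable $C^*$-algebras}, Trans. Amer. Math. Soc. \textbf{366} (2014), 2327--2343.

\bibitem{Vigdorovich} I. Vigdorovich, \emph{Selfless reduced $C^*$-algebras of linear groups}, arXiv:2602.10616.

\bibitem{Villadsen} J. Villadsen, \emph{On the stable rank of simple $C^*$-algebras}, J. Amer. Math. Soc. \textbf{12} (1999), 1091--1102.

\bibitem{VDN} D. V. Voiculescu, K. J. Dykema and A. Nica, \emph{Free random variables}, CRM Monograph Series, vol.~1, American Mathematical Society, 1992.

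\bibitem{Zhang} S. Zhang, \emph{Certain $C^*$-algebras with real rank zero and their corona and multiplier algebras. Part I}, Pacific J. Math. \textbf{155} (1992), 169--197.

\end{thebibliography}

\end{document}
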